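\documentclass[12pt,notitlepage]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\mz}{\mathbb Z}
\newcommand{\mq}{\mathbb Q}
\newcommand{\mr}{\mathbb R}
\newcommand{\thalf}{\tfrac12}
\newcommand{\bL}{\mathbf L}
\newcommand{\bE}{\mathbf E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\fg}{\mathfrak g}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Ad}{Ad}
\newtheorem{mytheo}{Theorem}[section]
\newtheorem{myprop}[mytheo]{Proposition}
\newtheorem{mylemma}[mytheo]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{The zeros of $GL(3)\times GL(2)$ $L$-functions, on average}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Convolve a fixed Maass cusp form for $SL(3,\mz)$ with the Maass cusp forms for $SL(2,\mz)$ of spectral parameter about $T$. We prove that a positive proportion of the zeros of these degree six $L$-functions, up to height $T/2$, lie on the critical line. We also prove a zero density estimate and a central limit theorem of Selberg's type. The main tool is a mean value theorem for Dirichlet polynomials that are longer, by a power of $T$, than the size of the family.
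\end{abstract}
\maketitle

\section{Introduction}
Let $\phi$ be a fixed Hecke--Maass cusp form for $SL(3,\mz)$, let $u_j$ run over the Hecke--Maass cusp forms for $SL(2,\mz)$, and put $L_j(s)=L(u_j\times\phi,s)$. Young \cite{Y} obtained the Lindel\"of-consistent bound $T^{3+\varepsilon}$ for the second moment of $L_j(\frac12+it)$, summed over even $u_j$ with spectral parameter $T<t_j\le 2T$ and integrated over $|t|\le T^{1-\varepsilon}$. This family has about $T^3$ members, and each $L$-value is a sum of about $T^3$ terms. The bound therefore uses up the orthogonality of the family and leaves no room for a mollifier. Our purpose is to make such room, and to use it to locate the zeros.

For $T<t_j\le 2T$, the function $L_j(s)$ has $(\frac3\pi+o(1))T\log T$ zeros $\beta+i\gamma$ in the critical strip with $|\gamma|\le T/2$. Let $N_{j,0}(T)$ count those of odd order with $\beta=\frac12$.

\begin{mytheo}\label{thm:zeros}
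A positive proportion of these zeros lie on the critical line: for large $T$,
\[
\sum_{T<t_j\le 2T}N_{j,0}(T)\gg T^3\log T.
\]
Moreover, for each $\eta>0$ there is a $B$ with the following property. For large $T$, the pairs $(j,t)$ with $T<t_j\le 2T$ and $|t|\le T/2$ for which $L_j$ has no zero $\frac12+i\gamma$ of odd order with $|\gamma-t|\le B/\log T$ have total measure at most $\eta T^3$.
\end{mytheo}

Put $\alpha_j=1/L(\mathrm{sym}^2u_j,1)$. By the \emph{harmonic measure} we mean the probability measure on the above pairs $(j,t)$ that is proportional to $\alpha_j\,dt$.

\begin{mytheo}\label{thm:clt}
The zeros lie at average distance $O(1/\log T)$ from the critical line:
\[
\sum_{T<t_j\le 2T}\alpha_j\sum_{|\gamma|\le T/2}|\beta-\thalf|\ll T^3 .
\]
Under the harmonic measure, $\log|L_j(\frac12+it)|/\sqrt{\frac12\log\log T}$ tends in distribution to a standard Gaussian.
\end{mytheo}

Both results come from a mean value estimate with no loss of logarithms, Theorem \ref{thm:mean} below. Its simplest consequence is the following.

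\begin{mytheo}\label{thm:twist}
There is an absolute $\delta>0$ such that, for arbitrary complex numbers $x_n$,
\[
\int_{-T}^{T}\sum_{t_j\le T}|L_j(\thalf+it)|^2\Big|\sum_{n\le T^\delta}x_n\lambda_j(n)n^{-it}\Big|^2dt\ll T^{3+\varepsilon}\sum_n|x_n|^2 .
\]
\end{mytheo}

{\bf Remarks.}
\begin{itemize}
\item The results are unconditional, and $\phi$ need not be self-dual or tempered.
\item For $\zeta(s)$, Theorems \ref{thm:zeros} and \ref{thm:clt} are Selberg's \cite{S1,S2}. Hafner \cite{Ha} extended the first to degree two. For Dirichlet twists in degree at most three, positive proportions were obtained by Conrey, Iwaniec and Soundararajan \cite{CIS}; see also \cite{CKLT}. There the family has size $Q^2$ and the sums have length at most $Q^{3/2}$, so a mollifier fits within the range of the large sieve.
\item Theorem \ref{thm:twist} is an analogue, one rank higher, of the twisted fourth moment of $\zeta(s)$ \cite{DI}. By amplification it gives a subconvex bound for $t_j-|t|\asymp T$, but better ones are known \cite{Mu,Hu}.
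\item Our $\delta$ and our proportion are very small, and we have not computed them. We prove nothing about the zeros of an individual $L_j$, nor about the $GL(3)$ shifted convolution problem raised in \cite{Y}.
\end{itemize}

For arbitrary coefficients, a polynomial longer than $T^3$ can be large in mean square, so the automorphy of $\phi$ must be used. We bound the mean square by the $L^2$-mass, along a $GL(2)$-orbit, of a high frequency vector in the representation generated by $\phi$. The two Casimir equations make this mass nearly invariant under a two-dimensional unipotent group. The orbits of that group equidistribute at a polynomial rate, also on congruence covers, and this rate pays for the mollifier.

The invariance was discovered by Nelson and Venkatesh \cite{NV}, who combined it with Ratner's theorem to evaluate moments on compact quotients, without a rate. Our vectors are modelled on those of Nelson \cite{N}. The equidistribution statement that we need is close to results of Lindenstrauss, Mohammadi, Wang and Yang \cite{LMW,LMWY,Ya} and of Sarkar \cite{Sa}. We include a short proof, which follows their strategy of increasing the dimension and then applying a spectral gap, and which borrows the multislicing idea of B\'enard and He \cite{BH}. Our group is large enough that no projection theorem is required. Writing the mollifier as a Fourier integral of Euler products is a device from sieve theory; see \cite[Appendix D]{GT}.

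\section{Notation}
Implied constants may depend on $\phi$ and $\varepsilon$, but those in exponents such as $T^{O(\delta)}$ are absolute. The letters $c,C$ denote positive constants that may change from line to line. We normalize the coefficients $A(m,n)$ of $\phi$ as in \cite{Go}, so that
\[
L_j(s)=\sum_{m,n\ge1}A(m,n)\lambda_j(n)(m^2n)^{-s}.
\]

For $m\in\mq_{>0}$ and integers $n\ge1$, put $\chi_{m,n}=\lambda_j(n)(m^2n)^{-it}$. Then
\[
\chi_{m,n}\chi_{m',n'}=\sum_{d\mid(n,n')}\chi_{mm'd,\,nn'/d^2},\qquad \overline{\chi_{m,n}}=\chi_{1/(mn),\,n}.
\]
The irreducible characters $\prod_p\det(X_p)^{v_p(m)}\operatorname{tr}\mathrm{Sym}^{v_p(n)}(X_p)$ of the compact group $\mathbb K=\prod_pU(2)$ obey the same relations, and we also call them $\chi_{m,n}$. A finite linear combination $P$ of the $\chi_{m,n}$ is thus both a function of $(j,t)$ and a function on $\mathbb K$. We write $\|P\|_k$ for its norm in $L^k(\mathbb K)$. Let $\cP(X)$ consist of the $P$ in which $n$ and the numerator and denominator of $m$ are at most $X$.

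Put $\bL=\sum A(m,n)(m^2n)^{-1/2}\chi_{m,n}$, a formal series, and define $\beta_P$ by
\[
P\bL=\sum_{m,n}\beta_P(m,n)\chi_{m,n}.
\]
With $a_i(p)$ the Satake parameters of $\phi$, set
\[
\bL_Z(\tau)=\prod_{p\le Z}\prod_{i=1}^3\det\big(1-a_i(p)p^{-1/2-i\tau}X_p\big)^{-1},\qquad \bL_Z=\bL_Z(0),\qquad \kappa(P)=\frac{\|P\bL_Z\|_2^2}{\|\bL_Z\|_2^2}.
\]
Thus $\bL_Z$ is the $Z$-smooth part of $\bL$. In $\kappa(P)$ we take any $Z$ at least as large as the primes occurring in $P$; the value does not depend on this choice.

Let $G=SL(3,\mr)$, identified with $GL(3,\mr)/\mr^\times$, and let $\Gamma=SL(3,\mz)$. Give $\mathcal X_q=\Gamma(q)\backslash G$ its invariant probability measure, and put $\mathcal X=\mathcal X_1$. The Lie algebra $\fg$ acts by right derivatives, and $E_{ik}$ are the matrix units. Let $1/\hgt(g)$ be the length of the shortest nonzero vector in $\mz^3g$ or its dual. We embed $GL(2)$ by $h\mapsto\operatorname{diag}(h,1)$, write $\mathcal N$ for its upper unipotent subgroup, and put
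\[
d_{m,n}=\operatorname{diag}(mn,m),\qquad n(b)=I+b_1E_{13}+b_2E_{23}\quad(b\in\mr^2).
\]
Finally, $\ell(h)$ is the length of the shortest nonzero vector in $\mz^2h$.

\section{Basic tools}
\subsection{Hecke eigenvalues}
Rankin--Selberg theory gives
\begin{equation}\label{eq:RS}
\sum_{m^2n\le x}|A(m,n)|^2\asymp x\qquad(x\ge1).
\end{equation}
Put $\epsilon_p=p^{-1/2}\max_i|a_i(p)|\ll p^{-1/2}(1+|A(1,p)|)$. The Kim--Sarnak exponent $5/14$ \cite{KS} and the prime number theorem for $\phi\times\widetilde\phi$ \cite{LWY} give, for $x\ge2$,
\begin{equation}\label{eq:primes}
\epsilon_p\le p^{-1/7},\qquad\sum_{x<p\le2x}\epsilon_p^2\ll\frac1{\log x},\qquad\sum_{p\le x}\frac{|A(1,p)|^2}{p}=\log\log x+O(1).
\end{equation}
We have $t_j^{-\varepsilon}\ll\alpha_j\ll t_j^\varepsilon$. By Kuznetsov \cite{Ku} and Luo \cite{Luo} respectively,
\begin{equation}\label{eq:Kuz}
\sum_{T<t_j\le2T}\alpha_j\lambda_j(n)=c\,T^2\mathbf 1_{n=1}+O(nT^{3/2}),\qquad\sum_{t_j\le2T}\alpha_j^{-1}\ll T^2 .
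\end{equation}
Write $\bE$ for the expectation under the harmonic measure. Integrating over $t$, we deduce
\begin{equation}\label{eq:orth}
\bE P=\int_{\mathbb K}P+O(T^{-1/4}\|P\|_2)\qquad(P\in\cP(T^{1/100})).
\end{equation}

\subsection{The approximate functional equation}
Let $\gamma_j(s)$ be the gamma factor of $L_j(s)$. The completed $L$-function is entire and satisfies $\Lambda_j(s)=w_j\overline{\Lambda_j(1-\bar s)}$ with $|w_j|=1$. Let $\theta(t)$ be a continuous argument of $w_j^{-1/2}\gamma_j(\frac12+it)$, so that $e^{i\theta(t)}L_j(\frac12+it)$ is real. The usual contour shift \cite[Theorem 5.3]{IK}, applied to the product of $L_j$ and $P$, gives
\begin{equation}\label{eq:AFE}
L_j(\thalf+it)P=D[P]+e^{-2i\theta(t)}\overline{D[\overline P]},\qquad D[P]=\sum_{m,n}\beta_P(m,n)\chi_{m,n}V_{j,t}(m^2n),
\end{equation}
where
\[
V_{j,t}(r)=\frac1{2\pi i}\int_{(2)}\frac{\gamma_j(\frac12+it+s)}{\gamma_j(\frac12+it)}\,r^{-s}e^{s^2}\frac{ds}s .
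\]
For $t_j,|t|\le2T$ and fixed $\sigma=\operatorname{Re}s>0$, Stirling's formula bounds the ratio of gamma factors by $O(T^{3\sigma}e^{C|s|})$. The terms with $m^2n>T^{3+\varepsilon}$ are therefore negligible.

Suppose that $T<t_j\le2T$ and $|t|\le2T/3$. Then $\theta'(t)=3\log T+O(1)$, and the bound for the ratio holds for $\sigma\ge-1/10$, where there are no poles by \cite{KS}. Hence $V_{j,t}(r)=V_0(r/T^3)+V_1(r/T^3)$, where
\begin{equation}\label{eq:V01}
V_0(x)=\frac1{2\pi i}\int_{(2)}x^{-s}e^{s^2}\frac{ds}s,\qquad x^kV_1^{(k)}(x)\ll_k\min(x,1/x)^{1/10},
\end{equation}
and only $V_1$ depends on $(j,t)$. We split $D[P]=D_0[P]+D_1[P]$ accordingly.

\subsection{The Kirillov model}
Let $\pi\subset L^2(\mathcal X)$ be the space of smooth vectors in the representation generated by $\phi$. Each $F\in\pi$ has an expansion
\begin{equation}\label{eq:Fourier}
F(g)=\sum_{\gamma\in\mathcal N(\mz)\backslash GL(2,\mz)}\ \sum_{m,n\ge1}\frac{A(m,n)}{mn}W_F(d_{m,n}\gamma g),
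\end{equation}
where $W_F(xg)=e(x_{12}+x_{23})W_F(g)$ for upper unipotent $x$. We use two standard facts. First, $\|F\|^2=c\int_{\mathcal N\backslash GL(2,\mr)}|W_F(h)|^2dh$ \cite{JS,Ba}, and the analogous integral gives the invariant norm at each finite place \cite{Be}. Second, every smooth function on $GL(2,\mr)$ that transforms in this way under $\mathcal N$ and is compactly supported modulo $\mathcal N$ is the restriction of some $W_F$ \cite[Proposition 5]{Ja}.

The next lemma is a form of Hecke's bound; compare \cite{BR}.

\begin{mylemma}\label{lem:cusp}
For all $F\in\pi$ and $R>0$ we have $\int_{\hgt>R}|F|^2\ll R^{-3}\|F\|^2$.
\end{mylemma}
\begin{proof}
Write $g=n(b)hk$ with $k\in SO(3)$. Then $dg=|\det h|^{-1}db\,dh\,dk$, and the last row of $g$, scaled to determinant one, has length $|\det h|^{-1/3}$. By unfolding and Parseval's formula, the lattices with a vector shorter than $1/R$ contribute
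\[
\ll\int_{SO(3)}\int_{\mathcal N\backslash GL(2,\mr)}|W_F(hk)|^2\,|\det h|^{-1}\sum_{m^2n<|\det h|/R^3}|A(m,n)|^2\,dh\,dk .
\]
This is $O(R^{-3}\|F\|^2)$ by \eqref{eq:RS}. For the dual lattice, apply the same argument to $F({}^tg^{-1})$.
\end{proof}

\section{Reduction to a mean value theorem}
\begin{mytheo}\label{thm:mean}
There are absolute constants $0<\delta<1/1000$ and $k_0$ with the following property. If $P\in\cP(T^\delta)$, $0<N\le T^{3+\delta}$ and $V\in C_c^\infty((\frac12,2))$, then
\begin{multline*}
T^{-3}\int_{-2T}^{2T}\sum_{t_j\le2T}\alpha_j\Big|\sum_{m,n}\beta_P(m,n)\chi_{m,n}V\Big(\frac{m^2n}N\Big)\Big|^2dt\\
\ll\|V\|_{C^{k_0}}^2\Big(\sum_{N/2<m^2n<2N}|\beta_P(m,n)|^2+\kappa(P)+T^{-\delta}\|P\|_2^2\Big).
\end{multline*}
\end{mytheo}
In this section we assume Theorem \ref{thm:mean} and deduce the results of the introduction.

\begin{proof}[Proof of Theorem \ref{thm:twist}]
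Apply \eqref{eq:AFE} with $P=\sum x_n\chi_{1,n}$, truncate at $T^{3+\varepsilon}$, move the contour to $\operatorname{Re}s=\varepsilon$, and use a dyadic partition of unity. A product $\chi_{1,n'}\chi_{m,n}$ has at most $d(n')$ terms, and a given $\chi_{m,n}$ occurs in at most $d(m^2n)^2$ such products. Cauchy's inequality with $Z=T^4$ therefore gives
\[
\|\overline P\bL_Z\|_2^2=\|P\bL_Z\|_2^2\ll T^\varepsilon\|P\|_2^2\prod_{p\le Z}(1+O(\epsilon_p^2))\ll T^{2\varepsilon}\|P\|_2^2 .
\]
This bounds the first two terms in Theorem \ref{thm:mean}, for both $P$ and $\overline P$.
\end{proof}

\subsection{The mollifier}
Let $K$ be a large constant and $Z=T^{\delta/(2K)}$. Fix $\psi\in C_c^\infty((-1,1))$ with $\psi(0)=1$, write $\psi(x)=\int\widetilde\psi(\xi)e^{-i\xi x}d\xi$, and define
\[
M=\int_{\mr}\widetilde\psi(\xi)\,\bL_Z\Big(\frac{\xi}{K\log Z}\Big)^{-1/2}d\xi .
\]
The coefficient of $\chi_{m,n}$ in $M$ is its coefficient in $\bL_Z^{-1/2}$ times $\psi(\log(m^2n)/(K\log Z))$. So $M$ has constant term $1$ and involves only integers with $m^2n\le T^{\delta/2}$. For $a=0,1,2$ put
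\[
P_a=M^{2-a}\overline M^{\,a}\in\cP(T^\delta),
\]
and let $\nu_a$ be the measure on $\mr$ that places the masses $|\beta_{P_a}(m,n)|^2$ at the points $\log(m^2n)$. Let $B\ge1$, let $T$ be large in terms of $K$ and $B$, and put $\eta=K^{-2}+C(K)/B$ with $C(K)$ sufficiently large. Dependence of implied constants on $K$ will be indicated.

\begin{mylemma}\label{lem:moll}
For fixed $k$ we have $\|\bL_Z^{1/2}M-1\|_k\ll1/K$ and $\|M\|_k\ll(\log T)^C$. Moreover,
\[
\kappa(P_a)\ll1/\log Z,\qquad\nu_a((-\infty,4\log T])\ll_K1,\qquad\nu_a(I)\ll\eta .
\]
Here $I$ is any interval of length at most $B^{-1}\log T$ that lies in $(0,4\log T]$ if $a=0$, and in $[\log T,4\log T]$ if $a=1,2$.
\end{mylemma}
\begin{proof}
If $S$ is a sum of independent mean zero variables bounded by numbers $c_p$, and $\sigma^2=\sum c_p^2$, then Hoeffding's inequality gives
\begin{equation}\label{eq:Hoeff}
\|S\|_k\ll\sigma\sqrt k,\qquad\|e^{|S|}\|_k\ll e^{Ck\sigma^2}.
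\end{equation}
Take $S=\log\bL_Z-\log\bL_Z(\xi/\log Z)$. Here $c_p\ll\epsilon_p\min(1,|\xi|\log p/\log Z)$, so $\sigma^2\ll\log(1+\xi^2)$ by \eqref{eq:primes}. Thus $\|e^{S/2}-1\|_k\ll|\xi|(1+|\xi|)^C$, and Minkowski's inequality proves the first claim. The second follows on applying \eqref{eq:Hoeff} to $\log\bL_Z$. We now have $\|P_a\bL_Z\|_2\ll1$, while $\|\bL_Z\|_2^2\gg\log Z$ by \eqref{eq:RS}. This bounds $\kappa(P_a)$.

Separating the primes up to $Z$ from the others gives $\nu_a=\nu'+\nu'*\nu''$. Here $\nu'$ is formed from the coefficients of $P_a\bL_Z$, and $\nu''$ from the nonconstant terms of $\bL$ that involve only primes exceeding $Z$. The measure $\nu'$ has mass $O(1)$ and is supported on $[-\log T,\infty)$. The mass of $\nu''$ below $5\log T$ is at most $\prod_{Z<p\le T^5}(1+O(\epsilon_p^2))\ll_K1$. Consider an interval of length $B^{-1}\log T$ below $5\log T$. Removing a prime that divides $m^2n$ exactly once, if there is one, we see that its $\nu''$-mass is
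\[
\ll_K\sup_y\sum_{\substack{p>Z\\|\log p-y|\le B^{-1}\log T}}\epsilon_p^2+\sum_{p>Z}\epsilon_p^4\ll_K\frac1B .
\]

It remains to show that $\nu'(I)\ll K^{-2}$. By the first claim, $P_a\bL_Z$ is within $O(1/K)$ in $L^2(\mathbb K)$ of $\exp(ia\operatorname{Im}\log\bL_Z)$. This settles $a=0$. For $a=1,2$, differentiate the last function along the flow $X_p\mapsto p^{-i\tau}X_p$, which multiplies $\chi_{m,n}$ by $(m^2n)^{-i\tau}$. The derivative has squared norm $\ll\sum_{p\le Z}\epsilon_p^2\log^2p\ll\log^2Z$. So the coefficients with $m^2n\ge T$ have square sum $\ll(\log Z/\log T)^2\le K^{-2}$.
\end{proof}

Write $\langle f\rangle=T^{-3}\sum_{T<t_j\le2T}\alpha_j\int_{|t|\le2T/3}f\,dt$. Suppose that $\omega>0$ is bounded, that $\omega(x)\asymp\omega(x+O(1))$, and that $\mathcal V^{(k)}(x)\ll_k\omega(x)$ for all $k\ge0$. Insert a dyadic partition of unity and a smooth majorant in $t$. Blocks that are far apart are orthogonal in $t$ up to a negligible error, so Theorem \ref{thm:mean} gives
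\begin{equation}\label{eq:long}
\Big\langle\Big|\sum_{m,n}\beta_{P_a}(m,n)\chi_{m,n}V_0\Big(\frac{m^2n}{T^3}\Big)\mathcal V(\log m^2n)\Big|^2\Big\rangle\ll\int_{|x|\le4\log T}\omega(x)^2\Big(d\nu_a(x)+\frac{dx}{\log Z}\Big)+o(1).
\end{equation}
For $a=0$ the numbers $m^2n$ are integers and $\beta_{P_0}(1,1)=1$. That term can be taken as a block of its own, and so may be omitted from both sides.

For $D_1$, we remove the dependence of $V_1$ on $(j,t)$ by Mellin inversion on each block. Then Cauchy's inequality, \eqref{eq:V01} and Lemma \ref{lem:moll} give
\begin{equation}\label{eq:D1}
\langle|D_1[P_a]|^2\rangle\ll\sum_{N=2^i\le T^{3+\delta}}\min\Big(\frac N{T^3},\frac{T^3}N\Big)^{1/10}\nu_a([\log N-1,\log N+1])+o(1)\ll\eta .
\end{equation}
Together with \eqref{eq:long} for $\mathcal V=1$, and \eqref{eq:AFE}, this shows that
\begin{equation}\label{eq:mollified}
\langle|D[P_a]|^2\rangle\ll_K1,\qquad\langle|L_j(\thalf+it)M^2|^2\rangle\ll_K1 .
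\end{equation}

\subsection{Proof of Theorem \ref{thm:zeros}}
We detect sign changes as in \cite{S1}. Let $\Delta=B/\log T$, and fix a smooth $g\ge0$ supported on $[-1,1]$ with $\int g=1$. Write $f^*(t)=\int g(y)f(t+\Delta y)\,dy$, and put $J_a=(e^{ia\theta}D[P_a])^*$. By \eqref{eq:AFE},
\[
(e^{i\theta}L_j|M|^2)^*=2\operatorname{Re}J_1,\qquad(L_jM^2)^*=J_0+\overline{J_2}.
\]
If $e^{i\theta}L_j$ does not change sign on $[t-\Delta,t+\Delta]$, the first quantity is at least as large as the second in absolute value. In that case
\begin{equation}\label{eq:detect}
|J_0-1|+2|J_1|+|J_2|\ge1 .
\end{equation}

We have $e^{ia\theta(t+\Delta y)}=e^{ia\theta(t)}T^{3ia\Delta y}(1+O(\Delta))$. By \eqref{eq:mollified} and \eqref{eq:D1}, we may drop the $O(\Delta)$ and replace $D$ by $D_0$, at a cost $O(\eta)$ in mean square. What is left of $e^{-ia\theta(t)}J_a$ is the sum in \eqref{eq:long}, with
\[
\mathcal V(x)=\int g(y)e^{-i\Delta y(x-3a\log T)}dy,\qquad\omega(x)=(1+\Delta|x-3a\log T|)^{-1}.
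\]
For $a=0$ its first term is $1+o(1)$. Cut the range of $x$ into intervals of length $1/\Delta$ and apply Lemma \ref{lem:moll}. For $a=1,2$ the range $x<\log T$ contributes $O_K(B^{-2})$, and in all cases $\int\omega^2dx/\log Z\ll K/B$. Hence
\[
\bE\big(|J_0-1|^2+|J_1|^2+|J_2|^2\big)\ll\eta .
\]
So \eqref{eq:detect} holds on a set of harmonic measure $O(\eta)$. By Cauchy's inequality and \eqref{eq:Kuz}, its unweighted measure is $O(\eta^{1/2}T^3)$. Choosing first $K$ and then $B$ large proves the second assertion. The first follows, since the family has measure $\gg T^3$ and one zero accounts for a set of $t$ of measure at most $2\Delta$. \qed

\subsection{Proof of Theorem \ref{thm:clt}}
Fix $K$, and view $f=L_jM^2$ as a Dirichlet series in $s=\frac12+it$ with first coefficient $1$. Littlewood's lemma gives
\begin{equation}\label{eq:Litt}
0\le2\pi\sum_{\substack{f(\beta+i\gamma)=0\\\beta>1/2,\ |\gamma|\le T/2}}(\beta-\thalf)=\int_{-T/2}^{T/2}\log|f(\thalf+it)|\,dt+O(\log T).
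\end{equation}
The first assertion follows from \eqref{eq:mollified} and the symmetry of the zeros of $L_j$. Also $\bE\log|f|\ge-o(1)$, so by concavity
\begin{equation}\label{eq:abslog}
\bE\big|\log|f|\big|\ll\log(2+\bE|f|^2)\ll1 .
\end{equation}

Let $\mathcal L=\log\log T$ and $Z'=T^{1/\mathcal L^2}$, and put
\[
S=\sum_{p\le Z'}\frac{A(1,p)}{\sqrt p}\chi_{1,p},\qquad E=\sum_{k\le\mathcal L^{3/2}}\frac{S^k}{k!}\in\cP(T^{o(1)}).
\]
By \eqref{eq:primes} and \eqref{eq:Hoeff}, $\|e^S\bL_Z^{-1}\|_4\ll\mathcal L^C$ and $\|E-e^S\|_4\ll\exp(-\mathcal L^{3/2})$. Lemma \ref{lem:moll} then gives $\|M^2E\|_2\ll\mathcal L^C$, and so $\bE|M^2E|^2\ll\mathcal L^C$ by \eqref{eq:orth}. Applying \eqref{eq:Litt} and the first inequality of \eqref{eq:abslog} to $M^2E$, and subtracting, we obtain
\[
\bE\big|\log|L_j(\thalf+it)|-\log|E|\big|\ll\log\mathcal L .
\]
With probability $1-o(1)$ we have $|S|\le\mathcal L$, and then $\log|E|=\operatorname{Re}S+o(1)$. By \eqref{eq:orth}, each fixed moment of $\operatorname{Re}S$ is within $o(1)$ of its moment on $\mathbb K$. There $\operatorname{Re}S$ is a sum of bounded independent mean zero variables with total variance $(\frac12+o(1))\mathcal L$. The method of moments finishes the proof. \qed

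The rest of the paper proves Theorem \ref{thm:mean}.

\section{Coherent vectors}
On an open subset of $GL(2,\mr)$ we use the coordinates
\[
h=\begin{pmatrix}1&x\\0&1\end{pmatrix}\begin{pmatrix}y_1y_2&0\\0&y_2\end{pmatrix}\begin{pmatrix}1&0\\z&1\end{pmatrix},\qquad y_1,y_2>0,\qquad dh=\frac{dx\,dy_1\,dy_2\,dz}{y_1^2y_2}.
\]
Call $F\in\pi$ \emph{coherent} if the restriction of $W_F$ to $GL(2,\mr)$ vanishes off this set and
\begin{equation}\label{eq:coh}
W_F(h)=T^{5/4}e(x)\,w\Big(\frac{y_1-T}{\sqrt T},\frac{y_2-T}{\sqrt T},\sqrt Tz\Big),
\end{equation}
where $w$ may depend on $T$ but stays in a bounded subset of $C_c^\infty(\mr^3)$. Then $\|F\|\ll1$. For a $3\times3$ matrix $X$ put
\[
\tau(X)=X_{12}+X_{23},\qquad\nabla_X=T^{-1/2}\big(X-2\pi iT\tau(X)\big).
\]
Let $C_2$ and $C_3$ be the symmetrizations of $\sum E_{ik}E_{ki}$ and $\sum E_{ik}E_{kl}E_{li}$. They act on $\pi$ by scalars.

\begin{mylemma}\label{lem:coh}
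Each $\nabla_X$ takes coherent vectors to coherent vectors.
\end{mylemma}
\begin{proof}
Let $\mathfrak p$ be spanned by the $E_{ik}$ other than $E_{31},E_{32}$. For $X\in\mathfrak p$ the claim follows from $E_{33}=-E_{11}-E_{22}$ and the formulas
\begin{gather*}
E_{21}=\partial_z,\qquad E_{11}=y_1\partial_{y_1}+z\partial_z,\qquad E_{22}=y_2\partial_{y_2}-y_1\partial_{y_1}-z\partial_z,\\
E_{12}=2\pi iy_1+z(y_2\partial_{y_2}-2y_1\partial_{y_1}-z\partial_z),\qquad E_{13}=2\pi iy_2z,\qquad E_{23}=2\pi iy_2 .
\end{gather*}

Next write $C_2$ and $C_3$ with $E_{31},E_{32}$ on the right, and put $B_i=E_{13}E_{i1}+E_{23}E_{i2}$. By $GL(2)$-invariance, the part of $C_3$ involving $E_{31},E_{32}$ is $3(B_1E_{31}+B_2E_{32})$ plus a left multiple of $E_{13}E_{31}+E_{23}E_{32}$. We thus have on $\pi$
\[
E_{13}E_{31}+E_{23}E_{32}=R_2,\qquad B_1E_{31}+B_2E_{32}=R_3,
\]
where $R_k$ has degree at most $k$ in the enveloping algebra of $\mathfrak p$. Its part of degree $k$ vanishes at $\tau$, because $\tau$ is nilpotent and $\tau(E_{31})=\tau(E_{32})=0$. So $T^{1/2-k}R_k$ preserves coherence. Since $[B_i,E_{k3}]=E_{i3}E_{k3}$ for $i,k\le2$, elimination gives
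\[
\mathcal DE_{31}=(B_2-E_{23})R_2-E_{23}R_3,\qquad\mathcal DE_{32}=E_{13}R_3-(B_1-E_{13})R_2,
\]
where $\mathcal D=E_{13}B_2-E_{23}B_1$. At $h\in GL(2,\mr)$, the operator $\mathcal D$ acts on any Whittaker function as $(2\pi i)^2$ times the derivative along
\[
h_{21}^2E_{21}+h_{21}h_{22}(E_{22}-E_{11})-h_{22}^2E_{12}=-(\det h)\,h^{-1}E_{12}h .
\]
It is therefore multiplication by $-(2\pi i)^3\det h$. As $\det h=y_1y_2^2\asymp T^3$ on the support of \eqref{eq:coh}, the operators $T^{-1/2}E_{31}$ and $T^{-1/2}E_{32}$ preserve coherence.
\end{proof}

Let $X_1=E_{21}+E_{32}$ and $X_2=E_{31}$, and let $U$ be the abelian group of the elements $v(\alpha,\beta)=\exp(\alpha X_1+\beta X_2)$. Substitute $X=2\pi iT\tau(X)+\sqrt T\,\nabla_X$ in $C_2$ and $C_3$. The constant terms vanish, and the linear terms are $4\pi iTX_1$ and $3(2\pi iT)^2X_2$. Hence, as differential operators on $G$,
\begin{equation}\label{eq:Casimir}
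X_k=\frac{C_{k+1}}{(k+1)(2\pi iT)^k}+p_k(\nabla)\qquad(k=1,2),
\end{equation}
where $p_k$ has degree at most three and bounded coefficients. In particular, $X_1$ and $X_2$ themselves preserve coherence.

\section{Passing to a period}
\subsection{Twisting}
Let $\chi_{m,n}$ act on left $GL(2,\mz)$-invariant functions on $G$ by
\[
F(g)\mapsto n^{-1/2}\sum_{ad=n}\ \sum_{b\bmod d}F\Big(m\begin{pmatrix}a&b\\0&d\end{pmatrix}g\Big),
\]
and write $F_P$ for the result of applying $P$ to $F$. The series $\Pi_{m,n}=n^{-1/2}\sum_\gamma W_F(d_{m,n}\gamma g)$ is sent to $\Pi_{mm',n}$ by $\chi_{m',1}$, and to $\Pi_{m,np}+\mathbf 1_{p\mid n}\Pi_{mp,n/p}$ by $\chi_{1,p}$. So \eqref{eq:Fourier} gives
\begin{equation}\label{eq:FP}
F_P=\sum_{m,n}\beta_P(m,n)\Pi_{m,n}.
\end{equation}
Adelically, $F_P$ has the same archimedean component as $F$. Its finite component is fixed by $GL(2,\widehat\mz)$ and has Whittaker function $\beta_P(m,n)n^{-1/2}$ at $d_{m,n}$. The corresponding double coset has measure $n$. Since $\det GL(2,\widehat\mz)=\widehat\mz^\times$, the adelic norm is the norm on any $\mathcal X_q$ on which $F_P$ is defined. The local norm formula therefore gives
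\begin{equation}\label{eq:norm}
\|F_P\|^2=\kappa(P)\|F\|^2 .
\end{equation}
For $P\in\cP(T^\delta)$ we also have $F_P(g)=\sum c(h')F(h'g)$, where the $h'\in GL(2,\mq)$ have entries of height $T^{O(\delta)}$ and $\sum|c(h')|\ll T^{O(\delta)}\|P\|_2$.

Fix a nonnegative $f\in C_c^\infty(G)$ that is positive on a large compact set, and put
\[
\rho_{F,P}(h)=\int_Gf(g)|F_P(hg)|^2dg .
\]

\begin{mylemma}\label{lem:crude}
If $F$ is coherent, $P\in\cP(T^\delta)$ and $h\in GL(2,\mr)$, then
\[
\rho_{F,P}(h)\ll T^{O(\delta)}\|P\|_2^2\big(\ell(h)+\ell(h)^{-1}\big).
\]
\end{mylemma}
\begin{proof}
Since $\ell(h'h)=T^{O(\delta)}\ell(h)$, we may take $P=1$. By reduction theory, and after enlarging $f$, we may take $h=\operatorname{diag}(\ell',\ell)$ with $\ell'\ge\ell\asymp\ell(h)$. The map $g\mapsto\Gamma hg$ on the support of $f$ has multiplicity $\ll(\ell'/\ell)(\ell+1/\ell)(\ell'+1/\ell')$, as one sees by counting the possible entries of an element of $\Gamma$. On its image $\hgt\gg\max(1,\ell')(\ell\ell')^{-1/3}$. By Lemma \ref{lem:cusp} the image has mass $\ll\ell\ell'/\max(1,\ell')^3$. Multiplying the two bounds gives the result.
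\end{proof}

For $h$ of moderate size much more is true.

\begin{myprop}\label{prop:QUE}
There is an absolute $\delta_0>0$ with the following property. If $F$ is coherent, $P\in\cP(T^{\delta_0})$, and the entries of $h$ and $h^{-1}$ are at most $T^{\delta_0}$, then
\[
\rho_{F,P}(h)=\kappa(P)\|F\|^2\int_Gf+O(T^{-\delta_0}\|P\|_2^2).
\]
\end{myprop}

We now show that Proposition \ref{prop:QUE} implies Theorem \ref{thm:mean}. We may assume that $\|V\|_{C^{k_0}}=\|P\|_2=1$ and $N\gg T^{-2\delta}$. Put $b(m,n)=\beta_P(m,n)V(m^2n/N)$, and let $\mathcal M$ be the left side of the theorem.

\subsection{Bessel's inequality}
Fix a nonzero $w_1\ge0$ in $C_c^\infty((-1,1))$ and a small constant $c_0>0$. Let $W$ be given by \eqref{eq:coh} with $w(s_1,s_2,s_3)=w_1(s_1)w_1(s_2/c_0)w_1(s_3/c_0)$. On $\mathcal H=SL(2,\mz)\backslash GL^+(2,\mr)$ define, for $b\in\mr^2$,
\[
\Phi_b(h)=\sum_{\gamma\in\mathcal N(\mz)\backslash SL(2,\mz)}\ \sum_{m,n}\frac{b(m,n)}{\sqrt n}W(d_{m,n}\gamma hn(b)).
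\]
Note that $W(hn(b))=e(h_{21}b_1+h_{22}b_2)W(h)$, and that $\Phi_b$ is supported on $\det h\asymp Y$, where $Y=T^3/N\ge T^{-\delta}$.

\begin{mylemma}\label{lem:Bessel}
We have $\displaystyle\mathcal M\ll\int_{|b|\le1}\int_{\mathcal H}|\Phi_b(h)|^2dh\,db$.
\end{mylemma}
\begin{proof}
Put $\psi_t(y)=y^{it}w_1((y-T)/\sqrt T)$. In the representation generated by $u_j$ there is a vector $f_{j,t}$ whose $n$-th Fourier coefficient is $\lambda_j(n)n^{-1/2}W'(d_{1,n}h)$, where $W'(\operatorname{diag}(y,1))=\psi_t(y)$. By Rankin--Selberg theory, $\|f_{j,t}\|^2\asymp\alpha_j^{-1}T^{-1/2}$. Unfolding gives
\begin{equation}\label{eq:unfold}
\int_{\mathcal H}\Phi_b\overline{f_{j,t}}\,{\det}^{it}=\mathcal I(b)\sum_{m,n}b(m,n)\chi_{m,n},\qquad\mathcal I(b)=\int_{\mathcal N\backslash GL^+(2,\mr)}W(hn(b))\overline{W'(h)}(\det h)^{it}dh .
\end{equation}

In the Kirillov model $L^2(dy/|y|)$ of $u_j$, the Casimir equation reads
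\[
E_{21}=-(2\pi iy)^{-1}\big((y\partial_y-\thalf)^2+t_j^2\big).
\]
Thus $\|(E_{21}-2\pi i\xi)\psi_t\|\ll\sqrt T\|\psi_t\|$ with $\xi=(t_j^2-t^2)/(4\pi^2T)$. By unitarity, $\exp(zE_{21})\psi_t$ is within $O(c_0\|\psi_t\|)$ of $e(\xi z)\psi_t$ for $|z|\le c_0T^{-1/2}$. The $y_1$-integral in $\mathcal I(b)$ is therefore $e(-\xi z)(1+O(c_0))$ times a fixed positive number of size $T^{-3/2}$. The remaining phase is
\[
z(y_2b_1-\xi)+y_2b_2+\frac t\pi\log y_2 .
\]
If $b$ is within $T^{-1/2}$ of $(\xi/T,-t/(\pi T))$, this varies by $O(c_0)$ on the support of $W$, and so $|\mathcal I(b)|\gg T^{-5/4}$ once $c_0$ is small enough. These $b$ lie in the unit disc. Hence
\[
\int_{|b|\le1}|\mathcal I(b)|^2db\gg\alpha_jT^{-3}\|f_{j,t}\|^2 .
\]
Now apply to \eqref{eq:unfold} Bessel's inequality in $j$ for each $t$, and then Plancherel's formula in $t$.
\end{proof}

\subsection{Estimating the period}
Since
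\[
\frac{m^2n}N=\frac Y{\det h}\cdot\frac{\det(d_{m,n}\gamma h)}{T^3},
\]
and the last factor is $1+O(T^{-1/2})$, we can expand $V$ about $Y/\det h$. By \eqref{eq:FP},
\[
|\Phi_b(h)|\ll\sum_{k<k_0}|(F_k)_P(hn(b))|+T^{-100},
\]
where $F_k$ is the coherent vector attached to $(T^{-3}\det h-1)^kW(h)$. The remainder is negligible for large $k_0$, because the sum defining $\Phi_b(h)$ has $T^{O(1)}$ terms, each of size $T^{O(1)}$.

The operators $X_1,X_2$ preserve coherence and commute with $F\mapsto F_P$. Sobolev's inequality on $U$ thus bounds $|F_P(g)|^2$ by integrals of $|F'_P(gv)|^2$ over a unit ball in $U$, for finitely many coherent $F'$. Also $(h,b,v)\mapsto hn(b)v$ is a diffeomorphism onto an open subset of $G$. So for a measurable set $\mathcal E\subset\mathcal H$ on which $\det h\asymp Y$, with unit neighborhood $\mathcal E^+$,
\begin{equation}\label{eq:thicken}
\int_{\mathcal E}\int_{|b|\le1}|\Phi_b(h)|^2db\,dh\ll\sum_{F'}\int_{\mathcal E^+}\rho_{F',P}(h)\,dh+T^{-100}.
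\end{equation}
The set where $\det h\asymp Y$ has measure $O(1)$, and its part with $\ell(h)\le\ell$ has measure $O(\ell^2/Y)$. By \eqref{eq:thicken} and Lemma \ref{lem:crude}, this part contributes to Lemma \ref{lem:Bessel} an amount
\begin{equation}\label{eq:Hcusp}
\ll T^{O(\delta)}(\ell+\ell^3)/Y+T^{-100}.
\end{equation}
Put $\delta_1=\delta_0/4$, and take $\delta$ small in terms of $\delta_1$.

Suppose first that $Y\le T^{\delta_1}$. Then \eqref{eq:Hcusp} with $\ell=T^{-\delta_1}$ is $O(T^{-\delta})$. On the remaining set, Proposition \ref{prop:QUE} applies to a reduced representative $h$, and \eqref{eq:thicken} is $O(\kappa(P)+T^{-\delta_0})$.

Suppose next that $Y>T^{\delta_1}$. Then \eqref{eq:Hcusp} with $\ell=T^{2\delta}$ is $O(T^{-\delta})$. As a function of $b$, $\Phi_b(h)$ is an exponential sum with frequencies $(0,m)\gamma h$. These are distinct for distinct $(m,\gamma)$. When $\ell(h)\ge T^{2\delta}$ they are $1$-separated, since $m$ has denominator at most $T^\delta$. The $b$-integral is then bounded by a constant times its diagonal terms. After unfolding $\gamma$ and applying Parseval's formula in $x$, these contribute
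\[
\sum_m\int_{\mathcal N(\mz)\backslash GL^+(2,\mr)}\Big|\sum_n\frac{b(m,n)}{\sqrt n}W(d_{m,n}h)\Big|^2dh\ll\sum_{m,n}|b(m,n)|^2 .
\]
Theorem \ref{thm:mean} is thus reduced to Proposition \ref{prop:QUE}.

\section{Unipotent invariance}
Let $\cS(\Psi)$ be the sum of the supremum norms of the derivatives of $\Psi$ up to a large fixed order. For an integer $R\ge2$ put $a=\operatorname{diag}(R,1,R^{-1})$.

\begin{myprop}\label{prop:equi}
There are absolute constants $k_1$ and $c>0$, and for each $R$ a probability measure $\vartheta$ on $U$, with the following properties. For each fixed $i$ we have $\int\|v\|^id\vartheta(v)\ll_iR^{O(i)}$. If $q\le R$, $x\in\mathcal X_q$ and $\hgt(xa^{-k_1})\le R$, then
\[
\int_U\Psi(xv)\,d\vartheta(v)=\int_{\mathcal X_q}\Psi+O(R^{-c}\cS(\Psi)).
\]
\end{myprop}

\begin{proof}[Proof of Proposition \ref{prop:QUE}, assuming Proposition \ref{prop:equi}]
Open the square in $|F_P|^2$. Each term is a multiple of $F_1\overline{F_2}$, where $F_i(g)=F(h_ig)$, and it is defined on some $\mathcal X_q$ with $q\le T^{O(\delta_0)}$. Put $\mu(\Psi)=\int_{\mathcal X_q}\Psi F_1\overline{F_2}$. Periodizing $f$ gives
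\[
\int_Gf(g)F_1(hg)\overline{F_2(hg)}\,dg=\mu(\Psi),\qquad\int_{\mathcal X_q}\Psi=\int_Gf,\qquad\cS(\Psi)\ll T^{O(\delta_0)}.
\]

We have $\mu(X_k\Psi)=\langle[X_k,\Psi]F_1,F_2\rangle$, where $\Psi$ acts by multiplication. Insert \eqref{eq:Casimir}. The commutator with $C_{k+1}$ contributes nothing, because $F_1$ and $F_2$ lie in unitary representations with the same infinitesimal character. Also $[\nabla_X,\Psi]=T^{-1/2}X\Psi$, and by Lemma \ref{lem:coh} any fixed product of the $\nabla_X$ takes $F_1$ to a function of norm $O(1)$. So $\mu(X_k\Psi)\ll T^{-1/2}\cS(\Psi)$. Applying this to translates of $\Psi$ and integrating along $U$, we find that
\[
\mu(\Psi)=\int_{\mathcal X_q}\int_U\Psi(xv)\,d\vartheta(v)\,F_1(x)\overline{F_2(x)}\,dx+O(T^{-1/2}R^C\cS(\Psi)).
\]
Multiplication by $h_i$ changes heights by a factor $T^{O(\delta_0)}$. Lemma \ref{lem:cusp}, applied to the right translate of $F$ by $a^{k_1}$, shows that the set where $\hgt(xa^{-k_1})>R$ has $|F_i|^2$-mass $\ll T^{O(\delta_0)}R^{-3}$. Off that set we use Proposition \ref{prop:equi}. Taking $R$ to be a small fixed power of $T$ gives
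\[
\mu(\Psi)=\langle F_1,F_2\rangle\int_Gf+O(T^{-c+O(\delta_0)}).
\]
Sum over $h_1,h_2$, use \eqref{eq:norm}, and take $\delta_0$ small.
\end{proof}

\section{Final step: equidistribution}
It remains to prove Proposition \ref{prop:equi}. Let $v_1,v_2,\dots$ be independent random elements $v(\alpha,\beta)$ with density $\frac14e^{-|\alpha|-|\beta|}$. Given $x_0$ with $\hgt(x_0)\le R$, put
\[
x_{k}=x_{k-1}v_{k}a=x_0v^{(k)}a^k,\qquad v^{(k)}=\prod_{i\le k}a^{i-1}v_ia^{1-i}.
\]
Since $av(\alpha,\beta)a^{-1}=v(\alpha/R,\beta/R^2)$, the element $v^{(k)}$ has bounded density and exponential tails. For the same reason, when $k\ge1$, translation by a bounded element of $U$ changes the law of $x_k$ by a bounded factor. We shall take $\vartheta$ to be the law of $a^{-k_1}v^{(k_1)}a^{k_1}$. With $x_0=xa^{-k_1}$, the task is to show that $x_{k_1}$ is equidistributed. Until the last subsection we work on $\mathcal X$.

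Call an event \emph{likely} if it fails with probability $O(R^{-c})$ for some $c>0$. For random variables write $Z\lesssim Z'$ if, for every $\varepsilon>0$, the event $Z\le Z'+\varepsilon$ is likely. Write $Z\approx Z'$ if this holds in both directions. Constants may depend on $\varepsilon$, on $k$ and on the scale $s$ below, but not on $R$ or $x_0$.

\subsection{Preliminaries}
The nondivergence theorem of Kleinbock and Margulis \cite{KM} says the following. Let $g(\cdot)$ be a polynomial map of bounded degree from a disc to $G$. Suppose that for each nonzero $l\in\mz^3$ the suprema of $|lg|$ and $|l\,{}^tg^{-1}|$ on the disc are at least $r$, where $r\le1/3$. Then $\hgt(g)>H$ on a proportion $O((rH)^{-c})$ of the disc.

Apply this to $x_0v(\alpha,\beta)a^k$ on a disc of radius $R^\varepsilon$. The first coordinate of $lv(\alpha,\beta)a^k$ is $R^k(l_1+\alpha l_2+(\beta+\alpha^2/2)l_3)$, and the dual lattice behaves in the same way, so we can take $r\gg1/R$. Thus $\hgt(x_k)\le R^2$ is likely. At such points the injectivity radius is $\gg R^{-4}$.

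For a discrete random variable $A$, let $I(A\mid B)$ be $-\log_R$ of the conditional probability, given $B$, of the value that $A$ takes. It is nonnegative, and $I(A,A'\mid B)=I(A\mid B)+I(A'\mid A,B)$. Markov's inequality gives two further rules.
\begin{enumerate}
\item[(i)] Suppose that for each $\varepsilon>0$ there is a likely event on which $B$ determines $A$ up to $O(R^{d+\varepsilon})$ choices. Then $I(A\mid B)\lesssim d$. If $d=0$ we say that $B$ \emph{nearly determines} $A$.
\item[(ii)] We have $I(A\mid B,B')\lesssim I(A\mid B)$, since $R^{I(A\mid B,B')-I(A\mid B)}$ has mean at most $1$.
\end{enumerate}
So $I$ can be manipulated like Shannon entropy, with $\lesssim$ in place of $\le$.

Give $\mathcal X$ the metric induced by a left-invariant Riemannian metric on $G$. For each integer $s\ge1$, partition $\mathcal X$ into the Voronoi cells of a maximal $R^{-s}$-separated set. Let $\mathcal C_s(x)$ be the cell containing $x$, and put $I_k(s)=I(\mathcal C_s(x_k))$.

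\subsection{Increasing the dimension}
\begin{mylemma}\label{lem:drift}
For $k\ge1$ and $s\ge8$,
\[
I_{k+1}(s)\gtrsim\tfrac12I_k(s-1)+\tfrac16I_k(s)+\tfrac13I_k(s+1)+\tfrac43 .
\]
\end{mylemma}
\begin{proof}
For $-2\le i\le2$, let $\fg_i$ be the space on which $\Ad(a)$ acts by $R^{-i}$. Fix a basis of $\fg$ adapted to this grading and containing $X_1\in\fg_1$ and $X_2\in\fg_2$. A bar will denote omission of the $X_1$ and $X_2$ coordinates, and $[\,\cdot\,]_r$ will denote rounding down to the grid of mesh $R^{-r}$. Let $\pi_i$ be the projection to $\bigoplus_{l\ge i}\fg_l$.

Put $v=v_{k+1}$ and $\mathcal C=\mathcal C_{s-2}(x_k)$. Write $x_k=x_{\mathcal C}\exp Y$, where $x_{\mathcal C}$ is the center of the cell and $Y\ll R^{2-s}$. Define
\[
Q_i=(\mathcal C,[Y]_{s+i}),\qquad S_i=[\pi_i\Ad(v^{-1})Y]_{s+i},\qquad h_i=I(Q_i\mid Q_{i-1}).
\]
The variables $Q_i$ and $\mathcal C_{s+i}(x_k)$ nearly determine each other, so $h_i\approx I_k(s+i)-I_k(s+i-1)$.

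Suppose that $xva$ and $x'va$ lie in the same cell at scale $R^{-s}$. Then $x'=x\exp Y'$, where the $\fg_i$-component of $\Ad(v^{-1})Y'$ is $O(R^{-s-i})$. For $\|v\|\le R^\varepsilon$ we have $Y'\ll R^{2-s+O(\varepsilon)}$, and the error in the Campbell--Hausdorff formula is $O(R^{4-2s+O(\varepsilon)})=O(R^{-s-2})$. So $v$ and $\mathcal C_s(x_{k+1})$ nearly determine $(\mathcal C,S_{-1},S_0,S_1,S_2)$. Also $(Q_{i-1},v)$ nearly determines $\mathcal C$ and the $S_l$ with $l<i$. By the chain rule, and since $v$ is independent of $x_k$,
\begin{equation}\label{eq:slice}
I_{k+1}(s)\gtrsim I_k(s-2)+\sum_{i=-1}^2I(S_i\mid Q_{i-1},v).
\end{equation}
We claim that the four terms of the sum are respectively
\begin{equation}\label{eq:four}
\gtrsim h_{-1}-1,\qquad\gtrsim1+\tfrac12h_0,\qquad\gtrsim\tfrac13+\tfrac13h_1,\qquad\gtrsim1 .
\end{equation}
The lemma follows by adding them. The first bound holds because $\pi_{-1}$ has a one-dimensional kernel.

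For the others put $\overline Q_i=(Q_{i-1},[\overline Y]_{s+i})$. We first show that
\begin{equation}\label{eq:smooth}
I(Q_i\mid\overline Q_i)\approx2 .
\end{equation}
The upper bound is rule (i). For the lower bound, attach to each value $D$ of $\overline Q_i$ at height $O(R^2)$ the set $D^+\subset\mathcal X$ obtained by dilating its box by a large constant. These sets overlap boundedly. By Markov's inequality, it is likely that the value $D$ that occurs satisfies $\Pr(x_k\in D^+)\le R^\varepsilon\Pr(D)$. A cube $Q_i\subset D$ has $R^2$ translates by the elements $v(lR^{-s-i},l'R^{-s-i})$ with $0\le l,l'<R$. They lie in $D^+$, they overlap boundedly, and each has probability $\gg\Pr(Q_i)$. This proves \eqref{eq:smooth}.

Now $\Ad(v)$ fixes $X_1$ and $X_2$. So $(\overline Q_i,v,S_i)$ nearly determines $Q_i$ for $i=0,1$, and determines it up to $O(R^{1+\varepsilon})$ choices for $i=2$. With \eqref{eq:smooth}, this gives the last bound in \eqref{eq:four}. Since $(\overline Q_i,v)$ nearly determines $\overline S_i$, it also gives
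\begin{equation}\label{eq:bar}
I(S_i\mid Q_{i-1},v)\gtrsim2+H_i(v),\qquad\text{where }H_i(v)=I(\overline S_i\mid Q_{i-1},v)\quad(i=0,1).
\end{equation}

To bound $H_i(v)$, extend $X_1$ and the grading to a principal $\mathfrak{sl}_2$. Then $\fg$ becomes the space of pairs $(p_2,p_4)$ of polynomials of degrees at most $2$ and $4$. The operator $\operatorname{ad}X_1$ is differentiation, and $X_1,X_2$ span the constants. For $v=v(\alpha,0)$, the linear map underlying $\overline S_0$ records $p_2',p_4',p_4''$ at $-\alpha$, and the one underlying $\overline S_1$ records $p_4'(-\alpha)$. By interpolation, two distinct values of $\alpha$ give six independent functionals in the first case, and three distinct values give three independent functionals in the second.

Let $v',v''$ be independent copies of $v$. The relevant minors are then nonzero polynomials in $v,v',v''$, so they are likely to exceed $R^{-\varepsilon}$ in absolute value. Since $\overline Y$ has six coordinates and $I(\overline Q_i\mid Q_{i-1})\approx h_i-2$, subadditivity gives
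\[
H_0(v)+H_0(v')\gtrsim h_0-2,\qquad H_1(v)+H_1(v')+H_1(v'')\gtrsim h_1-5 .
\]
Let $r(x_k)$ be the conditional probability that $H_0(v)<\frac12(h_0-2)-\varepsilon$. The first inequality shows that $r^2$ has mean $O(R^{-c})$, so $r$ has mean $O(R^{-c/2})$. Thus $H_0(v)\gtrsim\frac12(h_0-2)$. In the same way $H_1(v)\gtrsim\frac13(h_1-5)$. Inserting these in \eqref{eq:bar} completes \eqref{eq:four}.
\end{proof}

Put $e_k(s)=8s-I_k(s)\le8s$. Lemma \ref{lem:drift} says that
\[
e_{k+1}(s)\lesssim\tfrac12e_k(s-1)+\tfrac16e_k(s)+\tfrac13e_k(s+1)\qquad(s\ge8).
\]
We have $e_k(7)\le56$ and $\frac12\cdot\frac56+\frac16+\frac13\cdot\frac65=\frac{59}{60}$. Induction on $k$ therefore gives
\begin{equation}\label{eq:deficit}
e_k(s)\lesssim56+100\,(59/60)^{k-1}(6/5)^s\qquad(s\ge7).
\end{equation}

\subsection{Applying the spectral gap}
Return to $\mathcal X_q$, and assume that $\int\Psi=0$ and $\cS(\Psi)\le1$. Let $m=600$, and let $\Psi_1(x)$ be the mean of $\Psi(xv^{(m)}a^m)$. This function is bounded and has Lipschitz constant $O(R^{2m})$.

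Matrix coefficients of unitary representations of $G$ without invariant vectors decay uniformly \cite{Oh}. In particular, $\langle g\Psi,\Psi\rangle\ll\|g\|^{-1/4}$, uniformly in $q$. If $v(\alpha,\beta)$ and $v(\alpha',\beta')$ are independent copies of $v^{(m)}$, then $a^{-m}v(\alpha',\beta')^{-1}v(\alpha,\beta)a^m$ has an entry $R^m(\alpha-\alpha')$. Hence
\[
\|\Psi_1\|_{L^2}\ll R^{-m/8}=R^{-75}.
\]

Take $s=2m+1$. By \eqref{eq:deficit} there is an absolute $k$ with $e_k(s)\lesssim57$. It is then likely that $x_k$ lies above a cell of $\mathcal X$ that has height $O(R^2)$ and probability at most $R^{58-8s}$. Each lift of such a cell to $\mathcal X_q$ has measure $\gg q^{-8}R^{-8s}$, and $\Psi_1$ varies on it by $O(1/R)$. Since $q\le R$, the mean of $\Psi_1(x_k)$ is
\[
\ll R^{66}\|\Psi_1\|_{L^1}+R^{-1}+R^{-c}\ll R^{-c}.
\]
This is the mean of $\Psi(x_{k+m})$. So Proposition \ref{prop:equi} holds with $k_1=k+m$, and Theorem \ref{thm:mean} is proved. \qed

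\end{document}
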